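\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sp}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\cac}{\mathcal{C}}
\newcommand{\cad}{\mathcal{D}}
\newcommand{\cag}{\mathcal{G}}
\newcommand{\cam}{\mathcal{M}}
\newcommand{\cao}{\mathcal{O}}
\newcommand{\cat}{\mathcal{T}}
\newcommand{\caw}{\mathcal{W}}
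\newcommand{\cax}{\mathcal{X}}
\newcommand{\cay}{\mathcal{Y}}
\newcommand{\caz}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Ve}{\mathsf{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bt}{\blacktriangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{N\'eron formal groups for algebraic varieties\\ and $p$-adic invariant cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a smooth proper variety $X$ over $\Q$ and a degree $i$ we attach a formal group over $\Z$ which plays the role of the completion of a N\'eron model. We show that at every prime, good or bad, the determinant of its Honda type is given by the Euler factor of $H^i(X)$. The main step is a computation of the Witt vector cohomology of an arbitrary regular model. It proves the $p$-adic local invariant cycle theorem in slopes less than one, conjectured by Wu and, in slope zero, by Flach and Morin.
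\end{abstract}

\section*{Introduction}

Honda showed that the completion of the N\'eron model for an elliptic curve over $\Q$ with $L$-series $\sum a_nn^{-s}$ is represented over $\Z$ by the formal group law with logarithm $\sum a_nx^n/n$ (see \cite{Ho1}, \cite{Ho}, \cite{Hi}). His theorem has been extended in two directions. Deninger and Nart \cite{DN} treated tori split over a tame abelian extension, and abelian varieties with real multiplication, outside a finite set of primes. Demchenko, Gurevich and Xarles \cite{DGX} then found the formal group law for those tori over $\Z$ itself. Stienstra \cite{St1}, \cite{St2} passed to varieties of any dimension and related their Artin--Mazur formal groups \cite{AM} to the Euler factors at primes of good reduction.

At a bad prime, the Artin--Mazur group of a model reflects the cohomology of the special fibre, whereas the Euler factor is defined by the generic fibre. To connect them one needs a $p$-adic local invariant cycle theorem in slopes less than one. Wu \cite{Wu} proved it for semistable models and conjectured it for all regular ones. Its slope zero part had been conjectured by Flach and Morin \cite{FM}. When $H^i(X,\cao_X)=0$, it amounts to the vanishing theorem of Berthelot, Esnault and R\"ulling \cite{BER}.

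In this article we prove Wu's conjecture and extend Honda's theorem to all smooth proper varieties, in all degrees and at all primes. We make no assumption on the ramification, nor on the existence of regular models. The method is to work with Witt vectors of the model itself, not only of its special fibre. Their cohomology classes have logarithms, and trace maps act on the logarithms one coefficient at a time. We combine this with Honda's theory, Tsuji's comparison theorem and Bhatt's vanishing theorems.

The paper is arranged as follows. In Section~1, we restate Honda's classification in terms of certain modules of power series, which we call Honda lattices. In Section~2, we attach an explicit space of power series to a $p$-adic Galois representation. We show that the Honda types of the lattices spanning this space are governed by the Euler factor (Theorem~\ref{euler}).

Section~3 introduces the logarithm on the Witt vector cohomology of a model. Section~4 is devoted to modifications of a regular scheme, for which we construct a left inverse to the pull-back. In Section~5, the image of the logarithm is computed for semistable models.

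These results are put together in Section~6. For every regular, proper and flat scheme $\cax$ over the integers of a $p$-adic field $K$, with special fibre $\cax_s$, we obtain
$$
H^i(\cax_s,W\cao)\otimes\Q\;\cong\;D_\cris\bigl(H^i(\cax_{\bar K},\Q_p)\bigr)^{<1}
$$
(Theorem~\ref{main}). The conjectures of Wu and of Flach and Morin mentioned above follow.

In Section~7, we define the N\'eron formal group $\Phi^i_X$ of a smooth proper variety $X$ over $\Q$. It is a formal group over $\Z$ of dimension $h=\dim H^i(X,\cao_X)$ and a birational invariant of $X$. It agrees with the Artin--Mazur group of a regular model whenever the latter exists. For every prime $p$, its Honda type $u_p$ satisfies
$$
\det u_p=({\rm unit})\cdot p^hP_p(\bt/p),
$$
where $P_p(p^{-s})^{-1}$ is the Euler factor of $H^i(X)$, defined by means of $D_\cris$ (Theorem~\ref{global}). For $h=1$, the Euler factors therefore determine $\Phi^i_X$. Theorems~\ref{main} and~\ref{global} are our main results. As an application, we extend Stienstra's congruences for Calabi--Yau hypersurfaces to the bad primes.

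Section~8 returns to tori and abelian varieties, which correspond to $i=0$ and $i=1$. In particular, we prove Honda's theorem over $\Z$ for all those which have multiplication by the integers of a field of degree equal to the dimension (Theorem~\ref{neron}).

We use the following notation. Put $\Lambda=\Z_p[[\bt]]$, and let $v$ be the valuation of $\bar\Q_p$ with $v(p)=1$. For a finite-dimensional $\Q_p$-space $H$, denote by $H_\Lambda=H\otimes_{\Z_p}\Lambda\subset H[[\bt]]$ the space of series with bounded coefficients. Define an operator $\Fr$ on $H[[\bt]]$ by
$$
\Fr\Bigl(\sum_{n\ge0}c_n\bt^n\Bigr)=p\sum_{n\ge0}c_{n+1}\bt^n,\qquad\hbox{so that}\quad \Fr(\bt m)=pm.
$$
Linear maps $H\to H'$ are applied to series coefficientwise. For $N\subset H[[\bt]]$, the set of constant terms of its elements is $N(0)$. Finally, $A_\Q$ stands for $A\otimes\Q$.

\section{Honda types and Honda lattices}

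All formal groups are commutative, smooth and finite-dimensional. Let $H$ be a vector space over $\Q$ (resp.\ $\Q_p$). A {\it formal group in} $H$ is a formal group $\Phi$ over $\Z$ (resp.\ $\Z_p$) with an identification of $\Lie\Phi$ with a lattice in $H$. A homomorphism is determined by its tangent map, so we say that a linear map $H\to H'$ is a homomorphism $\Phi\to\Phi'$ if it is the tangent map of one. Two formal groups in $H$ are {\it strongly isomorphic} if $\id_H$ is an isomorphism between them.

Let $\bx$ be the column of variables $x_1,\ldots,x_h$, and $\bx^n$ the column of their $n$-th powers. The ring $\Lambda$ acts on series in $\Q_p[[\bx]]$ without constant term, $\bt$ being the substitution $\bx\mapsto\bx^p$. Let $u\in\M_h(\Lambda)$ satisfy $u\equiv pI_h\bmod\bt$. A column $\lambda\in\Q_p[[\bx]]^h$ with $\lambda\equiv\bx\bmod\deg2$ is {\it of type} $u$ if $u\lambda\equiv0\bmod p$.

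\begin{prop}\cite[Theorems 2 and 3, Proposition 3.3]{Ho}\label{honda}
\begin{description}
\item[(i)] $\lambda$ is the logarithm of a formal group law over $\Z_p$ if and only if it has a type.
\item[(ii)] Let two formal group laws over $\Z_p$ have logarithms of types $u$ and $u'$. A matrix $\alpha$ over $\Z_p$ is the linear coefficient of a homomorphism from the first to the second if and only if $u'\alpha=wu$ for some matrix $w$ over $\Lambda$.
\end{description}
\end{prop}

Let $H$ be a $\Q_p$-space of dimension $h$. A finitely generated $\Lambda$-submodule $N\subset H[[\bt]]$ is called a {\it Honda lattice} if
$$
\Fr N\subset N,\qquad N\cap\bt H[[\bt]]=\bt N,\qquad N(0)\ \hbox{spans}\ H.
$$
Let $\Phi$ be a formal group in $H$. A choice of coordinates identifies $H$ with $\Q_p^h$. If the corresponding logarithm is of type $u$, we put $N(\Phi)=pu^{-1}\Lambda^h$.

\begin{prop}\label{lattice}
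The map $\Phi\mapsto N(\Phi)$ is a bijection from the strong isomorphism classes of formal groups in $H$ to the Honda lattices in $H[[\bt]]$, and $\Lie\Phi=N(\Phi)(0)$. A linear map $\alpha$ is a homomorphism $\Phi\to\Phi'$ if and only if $\alpha N(\Phi)\subset N(\Phi')$.
\end{prop}

\begin{proof}
Let $B$ be a matrix over $\Q_p[[\bt]]$ with $B(0)=I_h$, and let $C\in\M_h(\Lambda)$. The equalities $\Fr B=BC$ and $pB^{-1}=pI_h-C\bt$ are equivalent. Hence $B\Lambda^h$ is a Honda lattice if and only if $u=pB^{-1}$ has entries in $\Lambda$. In this case $B\bx$ is of type $u$.

If $N$ is any Honda lattice, then $N/\bt N=N(0)$ is a lattice in $H$. Lifting a basis and applying Nakayama's lemma, we obtain $N=B\Lambda^h$ with $B(0)=I_h$.

Finally, $\alpha B\Lambda^h\subset B'\Lambda^{h'}$ means that $\alpha B=B'w$ with $w$ over $\Lambda$, i.e., $u'\alpha=wu$. Thus the last assertion is Proposition~\ref{honda}~(ii). Taking $\alpha=\id_H$, we see that $N(\Phi)$ is independent of the choices and determines $\Phi$.
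\end{proof}

In particular, any $u'\equiv pI_h\bmod\bt$ with $N(\Phi)=p\,u'^{-1}\Lambda^h$ is a left multiple of $u$, and so it is also a type of $\Phi$. When $\bt^n$ is replaced by $x^{p^n}$, the module $N(\Phi)$ becomes the set of logarithms of the $p$-typical curves in $\Phi$ (see \cite{Haz}).

A {\it $p$-type} of a formal group $\Phi$ over $\Z$ is a type of $\Phi\otimes\Z_p$. The next statement is the usual local--global principle.

\begin{prop}\label{glue}
Let $L$ be a lattice in a $\Q$-space $H$. For every prime $p$, let $N_p$ be a Honda lattice with $N_p(0)=L\otimes\Z_p$. Then there is a formal group $\Phi$ in $H$, unique up to strong isomorphism, with $N(\Phi\otimes\Z_p)=N_p$ for all $p$. A $\Q$-linear map $\alpha$ is a homomorphism $\Phi\to\Phi'$ if and only if $\alpha N_p\subset N'_p$ for all $p$.
\end{prop}

\begin{proof}
Fix a basis of $L$, and let $u_p=pI_h+\sum_{k\ge1}C_{p,k}\bt^k$ be a type corresponding to $N_p$. A series $\lambda=\sum A_n\bx^n/n$ with $A_n\in\M_h(\Z)$, $A_1=I_h$, is of type $u_p$ if and only if
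$$
A_n\equiv-\sum_{k\ge1,\ p^k\mid n}p^{k-1}C_{p,k}A_{n/p^k}\mod n\Z_p
$$
for all $n$. By the Chinese remainder theorem, we can choose the $A_n$ successively so that this holds for all $p$. The formal group law with logarithm $\lambda$ is integral at every prime, and hence is defined over $\Z$. The remaining assertions follow in the same way from Proposition~\ref{lattice}.
\end{proof}

\section{Formal groups belonging to a Galois representation}

Let $V$ be a $p$-adic representation of ${\rm Gal}(\bar\Q_p/\Q_p)$. We call it {\it effective} if it is potentially semistable and $\Fil^0D_\dR(V)=D_\dR(V)$. For such $V$ put
$$
D=D(V)=D_\cris(V),\qquad H=H(V)=D_\dR(V)/\Fil^1,
$$
and let $\pr\colon D\to H$ be the natural map. The Frobenius $\phi$ is a linear automorphism of $D$, and the valuations of its eigenvalues are its {\it slopes}. Denote by $D^{<1}$ the summand with slopes less than 1, and put
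$$
P(V,T)=\det(1-T\phi\mid D).
$$
Filtered modules of semistable representations are weakly admissible \cite[5.4]{Fo}. Over a field where $V$ becomes semistable, this gives
\begin{equation}\label{wa}
\dim(D'\cap\Ker\pr)\le v(\det(\phi\mid D'))
\end{equation}
for every $\phi$-stable subspace $D'\subset D$.

For $x\in D$ define
$$
\ell_x=\sum_{n\ge0}\frac{\pr(\phi^nx)}{p^n}\,\bt^n,\qquad\hbox{and put}\qquad
\cam(V)=H_\Lambda+\{\ell_x: x\in D\}\subset H[[\bt]].
$$
These series satisfy
\begin{equation}\label{ell}
\Fr\ell_x=\ell_{\phi x},\qquad \ell_x=\pr(x)+p^{-1}\bt\,\ell_{\phi x}.
\end{equation}
The space $\cam(V)$ is functorial in $V$. Therefore, if $V$ is a direct summand of $V'$, then
\begin{equation}\label{summand}
\cam(V)=\cam(V')\cap H(V)[[\bt]].
\end{equation}

\begin{prop}\label{quot}
$\cam(V)$ is a $\Lambda$-module, and $x\mapsto\ell_x$ induces a bijection $D^{<1}\to\cam(V)/H_\Lambda$. Under this bijection, $\Fr$ corresponds to $\phi$, and $\bt$ to $p\phi^{-1}$.
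\end{prop}

\begin{proof}
If $x$ lies in the summand with slopes at least 1, then the sequence $(\phi/p)^nx$ is bounded, so $\ell_x\in H_\Lambda$. This proves surjectivity. The formulas for $\Fr$ and $\bt$ follow from (\ref{ell}). The characteristic polynomial $Q$ of $p\phi^{-1}$ on $D^{<1}$ is distinguished, and $Q(\bt)\cam(V)\subset H_\Lambda$. Dividing elements of $\Lambda$ by $Q$ with remainder, we see that $\cam(V)$ is a $\Lambda$-module.

The kernel $D'=\{x\in D^{<1}:\ell_x\in H_\Lambda\}$ is $\phi$-stable. On $D'$ the maps $\pr\circ(\phi/p)^n$ are bounded, while $(p\phi^{-1})^n$ tends to zero. Their composite is $\pr$, and hence $\pr(D')=0$. Now (\ref{wa}) gives $\dim D'\le v(\det(\phi\mid D'))$. Since all slopes of $D'$ are less than 1, we get $D'=0$.
\end{proof}

The next lemma is a variant of Laffaille's construction of strongly divisible lattices \cite{La}.

\begin{lemma}\label{laff}
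Put $D^1=\Ker\pr$. There is a lattice $\Delta\subset D$ such that $\phi\Delta\subset\Delta$ and $\phi(\Delta\cap D^1)\subset p\Delta$.
\end{lemma}

\begin{proof}
For a lattice $\Delta$ put $\theta\Delta=\phi\bigl(\Delta+p^{-1}(\Delta\cap D^1)\bigr)$. We need a lattice with $\theta\Delta\subset\Delta$. The operation $\theta$ preserves inclusions. If $\vol$ is the logarithm to base $p$ of a Haar measure, then
\begin{equation}\label{vol}
\vol\theta\Delta-\vol\Delta=\dim D^1-v(\det\phi).
\end{equation}

Start with any $\Delta_0$, put $\Delta_{n+1}=\Delta_n+\theta\Delta_n$, and let $\delta_n$ be the length of $\Delta_{n+1}/\Delta_n$. The module $\theta\Delta_{n+1}/\theta\Delta_n$ has length $\delta_n$ by (\ref{vol}), and it maps onto $\Delta_{n+2}/\Delta_{n+1}$. Hence $\delta_n$ does not increase. After renumbering we may suppose that $\delta_n=\delta$ for all $n$. Then the above surjections are bijective, i.e., $\theta\Delta_{n+1}\cap\Delta_{n+1}=\theta\Delta_n$. By induction on $m$,
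\begin{equation}\label{cap}
\theta\Delta_m\cap\Delta_{n+1}=\theta\Delta_n\qquad\hbox{for all } m\ge n.
\end{equation}

Let $D'$ be the largest subspace contained in $\Delta_\infty=\bigcup\Delta_n$. Then $\phi D'=D'$, and $\Delta''=\Delta_\infty/D'$ is a lattice in $D/D'$. Put $\Delta'_n=\Delta_n\cap D'$. Since $D'\subset\bigcup\theta\Delta_m$, equality (\ref{cap}) gives $\Delta'_{n+1}=\theta\Delta_n\cap D'$.

Choose a linear section $s\colon D/D'\to D$ which takes the image of $D^1$ into $D^1$. For large $n$ we have $\Delta_n=\Delta'_n\oplus s\Delta''$, and this decomposition is compatible with $D^1$. Therefore
$$
\Delta'_{n+1}=\theta\Delta_n\cap D'=\phi\bigl(\Delta'_n+p^{-1}(\Delta'_n\cap D^1)\bigr).
$$
Comparing volumes in $D'$, we find $\delta=\dim(D'\cap D^1)-v(\det(\phi\mid D'))$. By (\ref{wa}), $\delta=0$, and so $\theta\Delta_n\subset\Delta_n$.
\end{proof}

\begin{prop}\label{hull}
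Let $M\subset H[[\bt]]$ be a finitely generated $\Lambda$-module with $M_\Q=\cam(V)$. Then there is a smallest Honda lattice $M^\natural$ containing $M$, and $M^\natural_\Q=\cam(V)$. If a linear map $\alpha\colon H\to H'$ takes $M$ into a Honda lattice $N'$, then $\alpha M^\natural\subset N'$.
\end{prop}

\begin{proof}
Take $\Delta$ as in Lemma~\ref{laff}, and a lattice $L'$ in a complement to $\pr(D)$ in $H$. Let $N$ be the $\Lambda$-module generated by $L'$ and the $\ell_x$, $x\in\Delta$. By (\ref{ell}), it is $\Fr$-stable and contains $p\pr(\Delta)$. Hence $N_\Q=\cam(V)$. For $x\in\Delta\cap D^1$ we have $\ell_x=\bt\,\ell_{\phi x/p}\in\bt N$. By Nakayama's lemma, $N$ is generated by $\dim H$ elements whose constant terms form a basis of $H$. Thus $N$ is a Honda lattice.

We have $M\subset p^{-k}N$ for some $k$. The intersection $M^\natural$ of all Honda lattices containing $M$ is a submodule of $p^{-k}N$, and it inherits the three defining conditions. For the same reason $M^\natural\cap\alpha^{-1}N'$ is a Honda lattice containing $M$, which gives the last assertion.
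\end{proof}

We say that a formal group $\Phi$ in $H(V)$ {\it belongs to} $V$ if $N(\Phi)_\Q=\cam(V)$.

\begin{thm}\label{euler}
Let $\Phi$ be an $h$-dimensional formal group which belongs to $V$.

{\rm I.} For any type $u$ of $\Phi$,
$$
\det u=\epsilon\,p^hP(V,\bt/p),\qquad\epsilon\in1+\bt\Lambda.
$$

{\rm II.} Let $E$ be a finite product of finite extensions of $\Q_p$ which acts on $V$, and let $\rho$ denote the induced action on $H(V)$. Suppose that $H(V)$ is free of rank one over $E$, and that the maximal order $\cao_E$ acts by endomorphisms of $\Phi$. Put $P_E(V,T)=\det_E(1-T\phi\mid D)$, computed over each factor of $E$. Then $pP_E(V,\bt/p)\in\cao_E[\bt]$, and its image under $\rho$ is a type of $\Phi$.
\end{thm}

\begin{proof}
I. We have $\Lambda^h/u\Lambda^h\cong N(\Phi)/p\Lambda^h$. By Proposition~\ref{quot}, after inverting $p$ this module becomes $D^{<1}$, with $\bt$ acting as $p\phi^{-1}$. The ring $\Lambda_\Q$ is a principal ideal domain. The theory of elementary divisors and the Weierstrass preparation theorem show that $\det u$ is equal to $\det(\bt-p\phi^{-1}\mid D^{<1})$ up to a unit of $\Lambda_\Q$. Equivalently,
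$$
\det u=c\,\epsilon'\det(1-p^{-1}\bt\phi\mid D^{<1}),\qquad c\in\Q_p^*,\quad\epsilon'\in1+\bt\Lambda.
$$
Putting $\bt=0$, we get $c=p^h$. The factor of $P(V,\bt/p)$ coming from the slopes at least 1 lies in $1+\bt\Lambda$, and the formula follows.

II. The lattice $\Lie\Phi$ is free over $\cao_E$ with one generator $e$. By Nakayama's lemma, $N(\Phi)=\cao_E[[\bt]]\,be$ for some $b\in1+\bt E[[\bt]]$. As in Proposition~\ref{lattice}, stability under $\Fr$ means that $u=p/b$ lies in $\cao_E[[\bt]]$, and $\rho(u)$ is a type of $\Phi$. Moreover, $(\cao_E[[\bt]]/u)_\Q\cong D^{<1}$ as $E[\bt]$-modules. The argument of part~I, applied over each factor of $E$, gives $u=\epsilon\,pP_E(V,\bt/p)$ with $\epsilon\in1+\bt\cao_E[[\bt]]$. Then $\rho(\epsilon^{-1}u)$ is also a type of $\Phi$.
\end{proof}

\section{Logarithms of Witt vector cohomology classes}

We fix an integer $i\ge0$. Let $\cax$ be a proper flat $\Z_p$-scheme with generic fibre $X$, and put $\cax_0=\cax\otimes\F_p$. Denote
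$$
H(X)=H^i(X,\cao_X),\qquad \caw(\cax)=\varprojlim_nH^i(\cax,W_n\cao_\cax),
$$
where $W_n$ stands for $p$-typical Witt vectors of length $n$. The sheaves $W_n\cao_\cax$ are torsion-free, and their sections are determined by the ghost components $w_0,\ldots,w_{n-1}$. We let $\Z_p$ act through the vectors with constant ghost components, and $\bt$ through the Verschiebung $\Ve$. Thus $\caw(\cax)$ becomes a $\Lambda$-module. Define
$$
\log\colon\caw(\cax)\to H(X)[[\bt]],\qquad \log\xi=\sum_{n\ge0}\frac{w_n(\xi)}{p^n}\,\bt^n,
$$
and denote the image of this map by $M(\cax)$. The map $\log$ is $\Lambda$-linear, is functorial in $\cax$, and takes the Witt vector Frobenius $\Fr$ to the operator $\Fr$ on series.

\begin{prop}\label{witt}
\begin{description}
\item[(i)] $\caw(\cax)$ is a finitely generated $\Lambda$-module.
\item[(ii)] There is a functorial exact sequence
$$
0\to H(X)_\Lambda\to\caw(\cax)_\Q\to H^i(\cax_0,W\cao)_\Q\to0,
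$$
and $\log$ is the identity on $H(X)_\Lambda$.
\item[(iii)] If $H^i(\cax,\cao)$ is torsion-free, then $M(\cax)$ is a Honda lattice. If $H^{i+1}(\cax,\cao)$ is also torsion-free, then $M(\cax)(0)=H^i(\cax,\cao)$.
\end{description}
\end{prop}

\begin{proof}
(i) Consider the exact sequences
\begin{equation}\label{dev}
0\to W_{n-1}\cao\stackrel{\Ve}{\longrightarrow}W_n\cao\to\cao\to0.
\end{equation}
They show that all $H^j(\cax,W_n\cao)$ are finitely generated over $\Z_p$. These modules are compact, so inverse limits preserve exactness. Hence $\caw(\cax)/\bt\caw(\cax)$ embeds in $H^i(\cax,\cao)$, and the topological Nakayama lemma applies.

(ii) For a section $a$ of $\cao_\cax$ put $\iota(a)=p[a]-\Ve[a^p]$. Its ghost vector is $(pa,0,0,\ldots)$, so $\iota$ is $\Z_p$-linear. The vector $\iota(a)$ vanishes on $\cax_0$, and its first component is $pa$. By induction on $n$, the map $(a_k)\mapsto\sum\Ve^k\iota(a_k)$ identifies $\cao_\cax^n$ with the kernel of $W_n\cao_\cax\to W_n\cao_{\cax_0}$. (These are the logarithmic coordinates of \cite{Zi}.) In the limit we get an exact sequence
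$$
\cdots\to H^j(\cax,\cao)[[\bt]]\to\varprojlim H^j(\cax,W_n\cao)\to H^j(\cax_0,W\cao)\to\cdots.
$$
The first arrow followed by $\log$ is multiplication by $p$. Therefore, after inverting $p$, this arrow is injective for every $j$. Dividing it by $p$, we obtain the required sequence.

(iii) If $\log\xi$ has zero constant term, then $w_0(\xi)\in H^i(\cax,\cao)$ is torsion. Hence it is zero, and $\xi\in\bt\caw(\cax)$. Together with (i) and (ii), this shows that $M(\cax)$ is a Honda lattice. Since $pa$ lifts to $\iota(a)$, the connecting maps $H^i(\cax,\cao)\to H^{i+1}(\cax,W_n\cao)$ are killed by $p$. If $H^{i+1}(\cax,\cao)$ is torsion-free, induction on $n$ shows that their targets are torsion-free and that they vanish.
\end{proof}

The {\it Artin--Mazur functor} of $\cax$ takes a nilpotent $\Z_p$-algebra $A$ to $H^i(\cax,1+\cao_\cax\otimes A)$. Its tangent space is $H^i(\cax,\cao)$, its module of $p$-typical curves is $\caw(\cax)$, and the logarithm of a curve is given by the map $\log$ (see \cite[II.2, II.4]{AM}, \cite{St1}). Thus, if this functor is a formal group, then its Honda lattice is $M(\cax)$.

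\begin{prop}\label{trace}
Let $g\colon\cay\to\cax$ be finite and locally free of degree $d$. There is a homomorphism $\Tr\colon\caw(\cay)\to\caw(\cax)$ such that $\Tr\circ g^*=d$ and $\log\circ\Tr={\rm tr}\circ\log$, where ${\rm tr}\colon H(Y)\to H(X)$ is the usual trace.
\end{prop}

\begin{proof}
Let $A$ be a torsion-free ring and $B$ a finite locally free $A$-algebra. The group $W_n(B)$ is a quotient of the group $1+tB[[t]]$ of big Witt vectors, whose ghost components are the coefficients of the logarithmic derivative. The norm to $1+tA[[t]]$ acts on these coefficients as the trace. Hence for $b\in W_n(B)$ there is a unique element of $W_n(A)$ with ghost components ${\rm tr}\,w_k(b)$. This defines compatible maps $g_*W_n\cao_\cay\to W_n\cao_\cax$. The higher direct images of $W_n\cao_\cay$ vanish by (\ref{dev}), and it remains to take cohomology.
\end{proof}

From now on, a {\it model} is a finite disjoint union of integral, proper and flat $\Z_p$-schemes with smooth generic fibre. By Nagata's theorem, every smooth proper $\Q_p$-scheme $X$ has a model. Put
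$$
V(X)=H^i(X\otimes_{\Q_p}\bar\Q_p,\Q_p).
$$
This representation is effective, and the de Rham comparison isomorphism identifies $H(V(X))$ with $H(X)$ functorially in $X$ (see \cite{Ts} and \cite[Appendix]{Ts2}). A birational morphism $X'\to X$ of smooth proper schemes induces an isomorphism $H(X)\to H(X')$, by which we identify these spaces.

\section{Modifications of regular schemes}

Let $(R,\fm)$ be a local ring and $Z$ an $R$-scheme. We write $H^j_\fm(Z,-)$ for cohomology with supports in the closed fibre. If $Z$ is excellent and integral, a {\it finite cover} of $Z$ is its normalization in a finite extension of the function field, taken inside a fixed algebraic closure.

\begin{prop}[Bhatt]\label{bhatt}
Let $R$ be an excellent regular local ring of characteristic $0$ and dimension $c$. Let $Z\to\Sp R$ be proper and birational, with $Z$ integral.
\begin{description}
\item[(i)] For any finite cover $Z'$ of $Z$, the map $H^c_\fm(R)\to H^c_\fm(Z',\cao)$ is injective.
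\item[(ii)] If $p\in\fm$, then $\varinjlim_{Z'}H^j_\fm(Z',\cao)=0$ for $j<c$.
\end{description}
\end{prop}

Part (i) holds because $R\to R\Gamma(Z',\cao)$ splits in the derived category \cite[Theorem 1.2]{Bh1}. Part (ii) is \cite[Proposition 3.6]{BMP} for the trivial line bundle. It also follows directly from \cite[Theorems 1.1 and 1.11]{Bh2}. Indeed, these say that $\varinjlim R\Gamma(Z',\cao/p)$ is the Cohen--Macaulay $R/p$-module $R^+/p$, where $R^+$ is the absolute integral closure. So $p$ is injective on the groups in (ii), which are $p$-power torsion.

\begin{lemma}\label{local}
Let $R$ and $Z$ be as above, with $R$ a $\Z_p$-algebra. Then
$$
H^c_\fm(\Sp R,W_n\cao)\to H^c_\fm(Z,W_n\cao)
$$
is bijective for every $n$.
\end{lemma}

\begin{proof}
Both schemes have dimension at most $c$, so $H^j_\fm$ vanishes for $j>c$. By (\ref{dev}), it is enough to prove surjectivity for $n=1$. The fibre of $Z$ over a point of codimension $e>0$ has dimension less than $e$. Hence for $b>0$ the support of $H^b(Z,\cao)$ has dimension at most $c-b-1$, and $H^{c-b}_\fm(H^b(Z,\cao))=0$. Since $H^0(Z,\cao)=R$, the Leray spectral sequence gives surjectivity.

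If $p\notin\fm$, the ghost components identify $W_n\cao$ with $\cao^n$, and injectivity follows from Proposition~\ref{bhatt}~(i).

Let $p\in\fm$. Put $A_n=H^c_\fm(\Sp R,W_n\cao)$ and $A_n^+=\varinjlim_{Z'}H^c_\fm(Z',W_n\cao)$. From (\ref{dev}) we get a commutative diagram with exact rows
$$
\begin{array}{ccccccc}
 & & A_{n-1} & \to & A_n & \to & A_1\\
 & & \downarrow & & \downarrow & & \downarrow\\
0 & \to & A^+_{n-1} & \to & A^+_n & \to & A^+_1,
\end{array}
$$
where the zero comes from Proposition~\ref{bhatt}~(ii) with $j=c-1$. The right vertical arrow is injective by Proposition~\ref{bhatt}~(i). By induction on $n$, so is the middle one. It factors through $H^c_\fm(Z,W_n\cao)$, which completes the proof.
\end{proof}

\begin{prop}\label{retract}
Let $\pi\colon\cax'\to\cax$ be a birational morphism of integral models, with $\cax$ regular. There is a homomorphism $r\colon\caw(\cax')\to\caw(\cax)$ such that $r\circ\pi^*=\id$ and $\log\circ\, r=\log$. In particular, $M(\cax')=M(\cax)$.
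\end{prop}

\begin{proof}
For a bounded complex $\cac$ of abelian sheaves on $\cax$, consider the coniveau spectral sequence \cite[Chapter IV]{Ha}
$$
E_1^{c,q}(\cac)=\bigoplus_{{\rm codim}\,x=c}H_x^{c+q}(\cac)\ \Longrightarrow\ H^{c+q}(\cax,\cac).
$$
If $E_1^{c,q}=0$ for $q>0$, it has an edge map $H^i(\cax,\cac)\to E_2^{i,0}(\cac)$.

Take $\cac=W_n\cao_\cax$ and $\cac'=R\pi_*W_n\cao_{\cax'}$. Since $\cax$ is Cohen--Macaulay, (\ref{dev}) gives $E_1^{c,q}(\cac)=0$ for $q\ne0$. Thus the edge map of $\cac$ is bijective. Further, $H^j_x(\cac')=H^j_\fm(Z,W_n\cao)$, where $R=\cao_{\cax,x}$ and $Z=\cax'\times_\cax\Sp R$. Hence $E_1^{c,q}(\cac')=0$ for $q>0$. By Lemma~\ref{local}, $\pi^*$ is an isomorphism between the rows $q=0$. We define
$$
r_n\colon H^i(\cax',W_n\cao)\to E_2^{i,0}(\cac')\cong E_2^{i,0}(\cac)\cong H^i(\cax,W_n\cao).
$$
By construction, $r_n\pi^*=\id$.

The spectral sequence is functorial. Therefore the maps $r_n$ commute with truncation of Witt vectors, with the ghost components, and with restriction to the generic fibre. On the generic fibre, $r_1$ is a left inverse of the isomorphism $H(X)\to H(X')$, and so it is the inverse. Thus $r=\varprojlim r_n$ has the required properties.
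\end{proof}

Birational invariance of the cohomology of $\cao$ for projective morphisms between regular schemes was proved by Chatzistamatiou and R\"ulling \cite{CR}. For us it is essential that $\cax'$ may have arbitrary singularities along the special fibre.

\section{Semistable models}

Let $K$ be a finite extension of $\Q_p$ with uniformizer $\varpi$ and residue field $k$. Let $\cay$ be a projective strictly semistable $\cao_K$-scheme with its usual log structure. We regard it as a model over $\Z_p$, with generic fibre $Y$. The representation $V(Y)$ is induced from $H^i(Y\otimes_K\bar K,\Q_p)$, so the two have the same $D_\cris$ and $D_\dR$.

Let $S$ be the $p$-adic completion of the divided power envelope of $W(k)[t]\to\cao_K$, $t\mapsto\varpi$. It carries the log structure defined by $t$ and the Frobenius with $t\mapsto t^p$. Put
$$
\cad=\Bigl(\varprojlim_mH^i_{\log\hbox{-}\cris}\bigl(\cay_0/(S/p^m)\bigr)\Bigr)_\Q,
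$$
and let $D_\HK$ be the $i$-th rational Hyodo--Kato cohomology of $\cay$.

\begin{prop}\label{hk}
\begin{description}
\item[(i)] {\rm\cite[\S5]{HK}, \cite[\S4.4]{Ts}} The map $\cad\to D_\HK$ given by $t\mapsto0$ has a $\phi$-equivariant $W(k)$-linear section $s$. The Hyodo--Kato map $D_\HK\to H^i_\dR(Y/K)$ is $s$ followed by the specialization $t\mapsto\varpi$.
\item[(ii)] {\rm\cite[Theorem 0.2]{Ts}} The $\phi$-module $D(V(Y))$ is the kernel of the monodromy operator on $D_\HK$. Its inclusion into $D_\dR(V(Y))=H^i_\dR(Y/K)$ is the Hyodo--Kato map.
\item[(iii)] {\rm\cite[Theorem 3.1]{Lo}, \cite[Lemma 3.1]{Wu}} The monodromy operator vanishes on $D_\HK^{<1}$, and $D_\HK^{<1}\cong H^i(\cay_0,W\cao)_\Q$.
\end{description}
\end{prop}

Here and below we use that the rational Witt vector cohomology of a proper $\F_p$-scheme depends only on its reduced subscheme \cite[Proposition 2.1]{BBE}. From the isomorphism in (iii) we need only the equality of dimensions.

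\begin{prop}\label{semi}
The map $\log$ is an isomorphism from $\caw(\cay)_\Q$ onto $\cam(V(Y))$.
\end{prop}

\begin{proof}
We first regard the Witt vectors of $\cay$ as a thickening of $\cay_0$. The kernel of $w_0\colon W_n\cao_\cay\to\cao_{\cay_0}$ is $pW_n\cao_\cay+\Ve W_{n-1}\cao_\cay$. It has divided powers, because
$$
(\Ve a)^j/j!=(p^{j-1}/j!)\,\Ve(a^j).
$$
Hence the scheme $\cat_{n,m}=(\cay_0,W_n\cao_\cay/p^m)$ is a divided power thickening of $\cay_0$. We compose the log structure of $\cay$ with the Teichm\"uller map $\cao_\cay\to W_n\cao_\cay$ and give $\cat_{n,m}$ the associated log structure. Then the immersion $\cay_0\to\cat_{n,m}$ is exact.

The canonical map $W(k)\to W(\cao_K)$, together with $t\mapsto[\varpi]$, defines a map $S\to W_n(\cao_K)$, as in the theory of displays. Through it, $\cat_{n,m}$ becomes an object of the log crystalline site of $\cay_0$ over $S/p^m$. Evaluation on this object gives maps
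$$
H^i_{\log\hbox{-}\cris}\bigl(\cay_0/(S/p^m)\bigr)\to H^i(\cay,W_n\cao/p^m),
$$
which are compatible in $m$ and $n$. The groups $H^j(\cay,W_n\cao)$ are finitely generated over $\Z_p$, so in the limit we get a map $e\colon\cad\to\caw(\cay)_\Q$.

We have $w_0(\Fr a)\equiv w_0(a)^p\bmod p$ and $\Fr[a]=[a]^p$. Thus $\Fr$ defines a morphism of log thickenings $\cat_{n,m}\to\cat_{n+1,m}$ which lifts the Frobenius of $\cay_0$ and lies over the Frobenius of $S$. Consequently $e\phi=\Fr e$. Further, $\cat_{1,m}=\cay\otimes\Z/p^m$. Hence $w_0e$ is the specialization $\cad\to H^i_\dR(Y/K)$ followed by the projection to $H(Y)$.

Let $\beta$ be the restriction of $e\circ s$ to $D=D(V(Y))$. By Proposition~\ref{hk}~(i),~(ii),
$$
w_n\beta(x)=w_0\Fr^n\beta(x)=\pr(\phi^nx),\qquad\hbox{i.e.,}\qquad\log\beta(x)=\ell_x.
$$
Consider the maps
$$
D^{<1}\stackrel{\beta}{\longrightarrow}\caw(\cay)_\Q/H(Y)_\Lambda\stackrel{\log}{\longrightarrow}H(Y)[[\bt]]/H(Y)_\Lambda.
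$$
By Proposition~\ref{quot}, the composite is injective with image $\cam(V(Y))/H(Y)_\Lambda$. By Propositions~\ref{witt}~(ii) and \ref{hk}~(iii), the first two spaces have the same finite dimension. So the first map is bijective and the second is injective. Since $\log$ is the identity on $H(Y)_\Lambda$, the assertion follows.
\end{proof}

\section{Main construction}

Let $X$ be a smooth proper $\Q_p$-scheme. Define
$$
M(X)=\sum_{\cax'}M(\cax')\subset H(X)[[\bt]],
$$
where $\cax'$ runs over the models whose generic fibre $X'$ is provided with a birational morphism to $X$.

\begin{lemma}\label{funct}
\begin{description}
\item[(i)] If $\cax$ is a regular model of $X$, then $M(X)=M(\cax)$.
\item[(ii)] For any morphism $f\colon Z\to X$ of smooth proper $\Q_p$-schemes, $f^*M(X)\subset M(Z)$. Equality holds if $f$ is birational.
\end{description}
\end{lemma}

\begin{proof}
We may suppose that $X$ and $Z$ are connected. Let $\cax'$ occur in the definition of $M(X)$.

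(i) The closure $\cax''$ of the graph of $X'\to X$ in $\cax'\times\cax$ is a model of $X'$ which maps to both factors. By Proposition~\ref{retract}, $M(\cax')\subset M(\cax'')=M(\cax)$.

(ii) Since $X$ is smooth and $X'\to X$ is proper and birational, any point of $X$ with values in a field lifts to $X'$ (Nishimura's lemma). So $f$ lifts to a rational map from $Z$ to $X'$. By Hironaka's theorem, it becomes a morphism on some smooth modification $Z'$ of $Z$. Taking the closure of the graph, we find a model $\caz'$ of $Z'$ which maps to $\cax'$. Hence $f^*M(\cax')\subset M(\caz')\subset M(Z)$. If $f$ is birational, the opposite inclusion holds by definition.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a smooth proper $\Q_p$-scheme.

{\rm I.} The $\Lambda$-module $M(X)$ is finitely generated, and $M(X)_\Q=\cam(V(X))$.

{\rm II.} If $\cax$ is a regular model of $X$, then $\log\colon\caw(\cax)_\Q\to\cam(V(X))$ is an isomorphism. It induces a functorial Frobenius-equivariant isomorphism
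$$
H^i(\cax_0,W\cao)_\Q\cong D_\cris(V(X))^{<1}.
$$
\end{thm}

\begin{proof}
I. We may suppose that $X$ is connected. Let $\cax$ be a model of $X$. By \cite[Theorem 6.5]{dJ}, there is an alteration $f\colon\cay\to\cax$, of some degree $d$, with $\cay$ as in Section~5.

By \cite[Th\'eor\`eme 5.2.2]{RG}, there is a blow-up $\pi\colon\cax'\to\cax$ over which the strict transform $\cay'$ of $\cay$ is flat. Then $\cay'\to\cax'$ is finite and locally free of degree $d$. We blow up $\cax'$ further until its generic fibre is smooth, and replace $\cay'$ by its pull-back. Thus we have a commutative square
$$
\begin{array}{ccc}
\cay' & \stackrel{q}{\longrightarrow} & \cay\\
\downarrow & & \downarrow\\
\cax' & \stackrel{\pi}{\longrightarrow} & \cax.
\end{array}
$$
Using Proposition~\ref{trace}, put
$$
\tau=\Tr\circ q^*\colon\caw(\cay)\to\caw(\cax'),\qquad
\tau_0={\rm tr}\circ q^*\colon H(Y)\to H(X')=H(X).
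$$
Then $\tau f^*=d\pi^*$, $\tau_0f^*=d$ and $\log\circ\,\tau=\tau_0\circ\log$.

The last equality gives $\tau_0M(\cay)\subset M(X)$. Since $\cay$ is regular, Lemma~\ref{funct} gives $f^*M(X)\subset M(\cay)$. As $f^*$ is injective on $H(X)$, the module $M(X)$ is finitely generated. The two inclusions also show that
$$
M(X)_\Q=\{m\in H(X)[[\bt]]: f^*m\in M(\cay)_\Q\}.
$$
By Proposition~\ref{semi}, $M(\cay)_\Q=\cam(V(Y))$. By Poincar\'e duality, $f^*$ makes $V(X)$ a direct summand of the representation $V(Y)$. It remains to apply (\ref{summand}).

II. Carry out the above construction for the regular model $\cax$, and take $r$ from Proposition~\ref{retract}. Then $r\tau f^*=d$, so $f^*\colon\caw(\cax)_\Q\to\caw(\cay)_\Q$ is injective. By Proposition~\ref{semi}, $\log$ is injective on $\caw(\cay)_\Q$, and hence also on $\caw(\cax)_\Q$. Its image is $\cam(V(X))$ by part~I and Lemma~\ref{funct}~(i). Finally, we divide by $H(X)_\Lambda$ and use Propositions~\ref{witt}~(ii) and \ref{quot}.
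\end{proof}

Let $K$ be a finite extension of $\Q_p$ with residue field $k$ and inertia group $I$. For a proper flat $\cao_K$-scheme $\cax$ with smooth generic fibre, Wu \cite[Proposition 1.1]{Wu} constructed a functorial $\phi$-equivariant map
$$
{\rm sp}'\colon H^i_{\rm rig}(\cax_k)\to D_\cris\bigl(H^i(\cax_{\bar K},\Q_p)\bigr).
$$
Its slope zero part corresponds to the specialization map in $p$-adic \'etale cohomology. He proved that ${\rm sp}'$ is bijective in slopes less than 1 when $\cax$ is semistable \cite[Theorem 1.1]{Wu}.

\begin{cor}
Let $\cax$ be a regular, proper and flat $\cao_K$-scheme. Then for every $i$,

{\rm I.} ${\rm sp}'$ is an isomorphism on the parts with slopes in $[0,1)$;

{\rm II.} the specialization map $H^i(\cax_{\bar k},\Q_p)\to H^i(\cax_{\bar K},\Q_p)^I$ is an isomorphism.
\end{cor}

\begin{proof}
We may suppose that $\cax$ is connected, and we regard it as a model over $\Z_p$. By \cite[Theorem 1.1]{BBE}, $H^i_{\rm rig}(\cax_k)^{<1}=H^i(\cax_0,W\cao)_\Q$ functorially. By Theorem~\ref{main}, the two spaces in part~I have the same dimension.

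Take $f\colon\cay\to\cax$ as in the proof of the theorem. Since $f^*$ is injective on $D_\cris$, the same theorem shows that it is injective on $H^i_{\rm rig}(\cax_k)^{<1}$. Now ${\rm sp}'$ is injective in slopes less than 1 for $\cay$, and hence, by functoriality, for $\cax$. This proves part~I, and part~II is its slope zero part.
\end{proof}

Part I of the Corollary is Conjecture 1.3 of \cite{Wu}, and part II is Conjecture 8 of \cite{FM}. If $H^i(X,\cao_X)=0$, then $\cam(V(X))=0$, and Theorem~\ref{main} recovers the vanishing theorem of \cite{BER} for finite residue fields. Our method gives no information on slopes at least 1. For results on the whole specialization map under hypotheses of semistable type, see \cite{CMN} and \cite{BV}.

\section{Varieties over $\Q$ and their $L$-series}

Let $X$ be a smooth proper scheme over $\Q$, and put $h=\dim H^i(X,\cao_X)$. For a prime $p$ denote $X_p=X\otimes\Q_p$ and
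$$
P_p(T)=P(V(X_p),T)\in\Z_p[T].
$$
Thus $P_p(p^{-s})^{-1}$ is the Euler factor of $H^i(X)$ in Fontaine's sense.

By Theorem~\ref{main} and Proposition~\ref{hull}, we have Honda lattices $N_p=M(X_p)^\natural$. For a suitable integer $b$, the scheme $X$ extends to a smooth proper scheme $\cax$ over $\Z[1/b]$ with all $H^j(\cax,\cao)$ torsion-free. For $p\nmid b$, Lemma~\ref{funct}~(i) and Proposition~\ref{witt}~(iii) give $N_p(0)=H^i(\cax,\cao)\otimes\Z_p$. Hence the $N_p(0)$ are the completions of one lattice in $H^i(X,\cao_X)$.

Proposition~\ref{glue} now provides a formal group $\Phi^i_X$ over $\Z$ in $H^i(X,\cao_X)$ with Honda lattices $N_p$. We call it the {\it N\'eron formal group} of $X$ in degree $i$. Other birationally invariant lattices in $H^i(X_p,\cao)$ are studied in \cite{MRS}; we do not compare them with $N_p(0)$.

\begin{lemma}\label{dirichlet}
Let $E$ be a number field, and let $\cao_E$ act on a formal group $\Phi$ over $\Z$, with matrix representation $\rho$ on $\Lie\Phi$. Suppose that for every prime $p$ there is $Q_p\in1+T\cao_E[T]$ such that $\rho(pQ_p(\bt/p))$ is a $p$-type of $\Phi$. Write $\prod_pQ_p(p^{-s})^{-1}=\sum a_nn^{-s}$. Then $\lambda=\sum\rho(a_n)\bx^n/n$ is the logarithm of a formal group law over $\Z$ which is strongly isomorphic to $\Phi$.
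\end{lemma}

\begin{proof}
The operator $\bt/p$ takes $\bx^n/n$ to $\bx^{pn}/(pn)$, so it corresponds to multiplication of the Dirichlet series by $p^{-s}$. Hence, as in \cite[Theorem 8]{Ho},
$$
\rho\bigl(pQ_p(\bt/p)\bigr)\lambda=p\sum_{p\nmid n}\rho(a_n)\bx^n/n\equiv0\mod p.
$$
It remains to apply Proposition~\ref{honda} at every prime.
\end{proof}

\begin{thm}\label{global}
Let $X$ be a smooth proper scheme over $\Q$, and $i\ge0$.

{\rm I.} For any morphism $f\colon Z\to X$ of smooth proper schemes, $f^*$ is a homomorphism $\Phi^i_X\to\Phi^i_Z$. It is an isomorphism if $f$ is birational.

{\rm II.} If $X_p$ has a regular model whose Artin--Mazur functor in degree $i$ is a formal group, then this group is strongly isomorphic to $\Phi^i_X\otimes\Z_p$.

{\rm III.} For every prime $p$ and every $p$-type $u_p$ of $\Phi^i_X$,
$$
\det u_p=\epsilon_p\,p^hP_p(\bt/p),\qquad\epsilon_p\in1+\bt\Z_p[[\bt]].
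$$

{\rm IV.} Let $h=1$. Then $pP_p(\bt/p)$ is a $p$-type of $\Phi^i_X$ for every $p$. If all $P_p$ lie in $\Z[T]$, and $\prod_pP_p(p^{-s})^{-1}=\sum a_nn^{-s}$, then the formal group law with logarithm $\sum a_nx^n/n$ represents $\Phi^i_X$ over $\Z$.
\end{thm}

\begin{proof}
I. By Lemma~\ref{funct}~(ii) and Proposition~\ref{hull}, $f^*M(X_p)^\natural\subset M(Z_p)^\natural$ for all $p$, with equality if $f$ is birational. Now apply Proposition~\ref{glue}.

II. The Honda lattice of the Artin--Mazur group of the model $\cax$ is $M(\cax)$. By Lemma~\ref{funct}~(i), it is equal to $M(X_p)$, and hence to $M(X_p)^\natural$.

III. By Theorem~\ref{main} and Proposition~\ref{hull}, $\Phi^i_X\otimes\Z_p$ belongs to $V(X_p)$. So Theorem~\ref{euler},~I applies.

IV. This follows from Theorem~\ref{euler},~II with $E=\Q_p$ and Lemma~\ref{dirichlet}.
\end{proof}

\noindent{\bf Remark.} The condition $P_p\in\Z[T]$ is expected always to hold. It does hold for a K3 surface and $i=2$, where $P_p$ is the usual $\ell$-adic factor. Indeed, the traces on the $\ell$-adic and $p$-adic Weil--Deligne representations are rational and agree \cite{Oc}, and both representations satisfy the weight--monodromy conjecture \cite{RZ}, \cite{Mo}, \cite{dJ}. Thus the formal Brauer group of a K3 surface over $\Q$ has a canonical extension to $\Z$, and this extension is the formal group of its $L$-series.

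\begin{cor}
Let $f\in\Z[T_0,\ldots,T_{i+1}]$, $i\ge1$, be a form of degree $i+2$ with coprime coefficients which defines a smooth hypersurface $X$ over $\Q$. Let $\beta_m$ be the coefficient of $(T_0\cdots T_{i+1})^{m-1}$ in $f^{m-1}$, and put $\beta_m=0$ if $m$ is not an integer. Let $p$ be any prime, and write $P_p(T)=1+b_1T+\cdots+b_rT^r$. Then there is $\delta\ge0$ such that
$$
v\bigl(\beta_m+b_1\beta_{m/p}+\cdots+b_r\beta_{m/p^r}\bigr)\ge v(m)-\delta
$$
for all integers $m\ge1$. If the hypersurface $f=0$ over $\Z_p$ is regular, one can take $\delta=0$.
\end{cor}

\begin{proof}
Let $\cax$ be this hypersurface over $\Z_p$. By \cite[Theorem 1]{St1}, its Artin--Mazur functor is the one-dimensional formal group with logarithm $\lambda=\sum\beta_mx^m/m$. Since $M(\cax)\subset M(X_p)^\natural$, the identity of $H(X_p)$ is a homomorphism from this group to $\Phi^i_X\otimes\Z_p$. In a suitable coordinate on the target, its linear coefficient is $p^\delta$ with $\delta\ge0$, and $\delta=0$ if $\cax$ is regular. Proposition~\ref{honda}~(ii) and Theorem~\ref{global},~IV give $p^{\delta+1}P_p(\bt/p)\lambda\equiv0\bmod p$. The coefficient of $x^m$ yields the assertion.
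\end{proof}

For primes of good reduction these congruences are due to Stienstra \cite{St2}.

\section{Tori and abelian varieties}

Let $G$ be a torus or an abelian variety over $\Q_p$ with rational Tate module $V_pG$, and put $V(G)=(V_pG)(-1)$. For a torus, $V(G)$ is the cocharacter group tensored with $\Q_p$. For an abelian variety, it is the first cohomology of the dual variety. In both cases $V(G)$ is effective, and $H(V(G))=\Lie G$ functorially in $G$. We denote by $\hat\cag$ the completion of the N\'eron model $\cag$ of $G$ along the zero section.

\begin{prop}\label{belongs}
$\hat\cag$ belongs to $V(G)$.
\end{prop}

\begin{proof}
By the N\'eron mapping property, $N(\hat\cag)_\Q$ is a subspace of $(\Lie G)[[\bt]]$ which is functorial in $G$. The same is true of $\cam(V(G))$. Hence equality of these spaces passes to products and to factors up to isogeny.

Every torus is such a factor of a product of Weil restrictions of $\G_m$ from finite extensions $K/\Q_p$. The identity component of the N\'eron model for this Weil restriction is the Weil restriction of $\G_m$ from $\cao_K$ \cite[Lemma 3.1]{NX}. Its completion is the Artin--Mazur group of the regular model $\Sp\cao_K$ in degree 0.

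Every abelian variety is such a factor of the Jacobian of a smooth projective curve with a rational point. Let $\cac$ be a regular model of this curve. The identity component of the N\'eron model for the Jacobian is ${\rm Pic}^0_{\cac/\Z_p}$ \cite[Section 9.5, Theorem 4]{BLR}. Its completion is the Artin--Mazur group of $\cac$ in degree 1.

In both cases $V(G)$ is the corresponding cohomology group, and Theorem~\ref{main},~II applies.
\end{proof}

Now let $G$ be a torus or an abelian variety of dimension $d$ over $\Q$, and put $G_p=G\otimes\Q_p$. Suppose that $\cao_E$ acts on $G$, where $E$ is a number field of degree $d$. Then $\Lie G$ is one-dimensional over $E$. Define
$$
L(G,E,s)=\prod_pP_{E\otimes\Q_p}(V(G_p),p^{-s})^{-1}.
$$
The polynomials in this product lie in $\cao_E[T]$. For a torus, $L(G,E,s)$ is the $L$-series of the primitive Dirichlet character which gives the Galois action on the character group. For an abelian variety, it is the $L$-series of a newform of weight 2 with coefficients in $E$. The newform exists by \cite{Ri} and \cite{KW}, and its factor at $p$ is computed by $D_\cris$ according to \cite{Sa}.

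\begin{thm}\label{neron}
Let $G$ be a torus or an abelian variety of dimension $d$ over $\Q$, and let $\cag$ be its N\'eron model over $\Z$.

{\rm I.} For every prime $p$ and every $p$-type $u_p$ of $\hat\cag$,
$$
\det u_p=\epsilon_p\,p^dP(V(G_p),\bt/p),\qquad\epsilon_p\in1+\bt\Z_p[[\bt]].
$$

{\rm II.} Suppose that $\cao_E$ acts on $G$, with $[E:\Q]=d$. Let $\rho\colon\cao_E\to\M_d(\Z)$ be the representation on $\Lie\cag$, and write $L(G,E,s)=\sum a_nn^{-s}$. Then the formal group law with logarithm $\sum\rho(a_n)\bx^n/n$ represents $\hat\cag$ over $\Z$.
\end{thm}

\begin{proof}
N\'eron models commute with the base change from $\Z$ to $\Z_p$. By Proposition~\ref{belongs}, $\hat\cag\otimes\Z_p$ belongs to $V(G_p)$, so part~I follows from Theorem~\ref{euler},~I. In part~II, the action of $\cao_E$ extends to $\cag$ by the N\'eron mapping property. It remains to apply Theorem~\ref{euler},~II and Lemma~\ref{dirichlet}.
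\end{proof}

For an elliptic curve and $E=\Q$, part II is Honda's theorem. For abelian varieties with real multiplication by $\cao_E$, it removes the exceptional primes of \cite{DN}. For a torus split over a tame abelian extension, part I agrees with the explicit type found in \cite[Theorem 4]{DGX}. Part II also covers the tori attached to Dirichlet characters of arbitrary conductor, which may be wildly ramified.

\end{document}
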